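\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\bs}{\mathbb{S}^2}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Cauchy laws for the continuous rotation]{Cauchy laws for the continuous rotation on the three-dimensional torus}
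\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the time that the line $x+tv$, $0\leq t\leq T$, spends in a subset of the three-dimensional torus. The set, the starting point and the speed are fixed, and only the direction $v$ is random. We prove that for every convex body the remainder, divided by $\log T$, converges to a Cauchy law whose scale is an explicit function of $v$. No smoothness is assumed, and the scale vanishes almost everywhere precisely when the body has zero affine surface area. For an arbitrary set of finite perimeter the normalized remainder is tight, and all its limit laws are mixtures of centred Cauchy laws. This extends a theorem of Dolgopyat and Fayad on balls with random radius, velocity and starting point.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the distribution of a straight line with random direction in the torus $\bt^3=\br^3/\bz^3$. We write $\bs$ for the unit sphere, equipped with surface measure, and $\lambda$ for Lebesgue measure on $\br^3$.

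\begin{definition}
Let $S\subset\br^3$ be a bounded Borel set, and put $\chi_S(y)=\sum_{m\in\bz^3}\one_S(y+m)$. The \emph{remainder} of $S$ for the continuous rotation with direction $v\in\bs$ and starting point $x$ is
\[
 \Delta_T(S,v,x)=\int_0^T\chi_S(x+tv)\,dt-T\lambda(S).
\]
If it is bounded in $T$, then $S$ is called a \emph{bounded remainder set} for $v$ and $x$.
\end{definition}

\begin{definition}\label{def:conv}
Let $\sigma\colon\bs\to[0,\infty)$ be measurable. Real functions $F_T$ on $\bs$ \emph{converge to the Cauchy law with scale $\sigma$} if
\[
 \int_{\bs}U(v)e^{i\omega F_T(v)}\,dv\longrightarrow\int_{\bs}U(v)e^{-|\omega|\sigma(v)}\,dv
\]
for every $\omega\in\br$ and every bounded measurable $U$.
\end{definition}

Equivalently, whenever $v$ has an absolutely continuous law, $F_T(v)$ converges in distribution to $\sigma(v)\mathfrak C$, where $\mathfrak C$ is a standard Cauchy variable independent of $v$.

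The first limit law for remainders of rotations is due to Kesten \cite{kesten1,kesten2}. He showed that for a discrete rotation of the circle with random angle and random starting point, the remainder of an interval after $N$ steps, divided by $\log N$, is asymptotically Cauchy. Dolgopyat and Fayad obtained higher-dimensional versions for analytic strictly convex bodies \cite{DF1} and for boxes \cite{DF2}.

For continuous rotations the answer depends strongly on the set and the dimension. Bounded remainders were found by Drmota \cite{drmota} for rectangles in $\bt^2$, and by Borda \cite{borda} for certain polytopes and algebraic directions in $\bt^d$. For analytic strictly convex bodies, it is shown in \cite{DF1} that the randomized remainder has a limit law without normalization if $d=2$, and after division by $T^{(d-3)/(2d-2)}$ if $d\geq4$. The dimension $d=3$ is critical, and the method of \cite{DF1} does not apply to it. A Cauchy law in this dimension was announced in \cite{DF1}, and established for balls in the sequel.

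\begin{theorem*}[Dolgopyat and Fayad {\cite[Section 10]{DF2}}]
Let $S$ be a ball of radius $r$ in $\bt^3$. If the radius, the velocity vector and the starting point are all random, then the remainder at time $T$, divided by $r\log T$, has a limit law of Cauchy type.
\end{theorem*}

The additional random parameters are used in an essential way. The starting point makes different Fourier modes orthogonal, and the radius randomizes the phases of the Fourier coefficients. In the discrete setting, Dolgopyat and Fayad expect the random dilation to be unnecessary \cite[remark after Theorem 2]{DF1}, and they ask whether their limit laws survive when the starting point is fixed \cite[Section 3.2]{DF3}. For flows in the critical dimension both questions have, to our knowledge, been open even for a ball.

We answer them here for all convex bodies, that is, compact convex sets with interior points. Some notation is needed to describe the scale. Let $h$ be the support function of $S$. By Alexandrov's theorem, for almost every $u\in\bs$ there are a point $p(u)\in\partial S$ with outer normal $u$ and a positive semidefinite map $Q(u)$ of $u^\perp$ such that
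\begin{equation}\label{eq:taylor}
 h(u+w)=h(u)+p(u)\cdot w+\tfrac12\,w\cdot Q(u)w+o(|w|^2),\qquad w\in u^\perp .
\end{equation}
Put $\gamma(u)=\sqrt{\det Q(u)}$. If $\partial S$ is smooth with positive Gauss curvature, then $\gamma(u)^{-2}$ is the curvature at $p(u)$. The integral of $\gamma^{3/2}$ is the affine surface area of $S$; see \cite{hug} and \cite[Section 10.5]{schneider}.

Let $B_3(t)=\{t\}(\{t\}-\frac12)(\{t\}-1)$ and
\[
 \Lambda(a,a';\theta,\theta')=\int_0^1\Big|a\big(B_3(\theta+\tau)-B_3(\theta)\big)+a'\big(B_3(\theta'+\tau)-B_3(\theta')\big)\Big|\,d\tau .
\]
For $y,y'\in\br^3$, let $\nu_{y,y'}$ be the limiting distribution in $\bt^2$ of $(k\cdot y,k\cdot y')$ as $k$ runs over the primitive vectors of $\bz^3$ in a large ball about the origin. This limit always exists. It is Lebesgue measure if no nontrivial integer combination of $y$ and $y'$ lies in $\bq^3$ (see Lemma \ref{lem:phases}). Finally, put
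\[
 \Psi_x(u)=\int_{\bt^2}\Lambda\big(\gamma(u),\gamma(-u);\theta,\theta'\big)\,d\nu_{p(u)-x,\,p(-u)-x}(\theta,\theta').
\]
Our main results are the following.

\begin{theorem}\label{thm:convex}
For every convex body $S\subset\br^3$ and every starting point $x$, the functions $\Delta_T(S,\cdot,x)/\log T$ converge, as $T\to\infty$, to the Cauchy law with scale
\begin{equation}\label{eq:scale}
 \sigma_{S,x}(v)=\frac{\pi^2}{12\,\zeta(3)}\int_{\bs\cap v^\perp}\Psi_x(u)\,d\ell(u),
\end{equation}
where $\ell$ denotes arc length.
\end{theorem}

\begin{theorem}\label{thm:perimeter}
Let $S\subset\br^3$ be a bounded Borel set of finite perimeter, and let $x$ be any starting point. Every sequence of times tending to infinity has a subsequence along which $\Delta_T(S,\cdot,x)/\log T$ converges to a Cauchy law with some scale $\sigma\in L^2(\bs)$. In particular, $\Delta_T(S,\cdot,x)=O(\log T)$ in measure.
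\end{theorem}

We record two consequences of Theorem \ref{thm:convex}.

\begin{corollary}\label{cor:ball}
Let $S$ be a ball with centre $c$ and radius $r$, let $x$ be any starting point, and let $v$ have any absolutely continuous law on $\bs$. Then $\Delta_T(S,v,x)/(r\log T)$ converges in distribution to $\varkappa\mathfrak C$, where $\varkappa>0$ depends only on $x-c$. If $x-c\notin\bq^3$, then
\[
 \varkappa=\frac{\pi^3}{6\,\zeta(3)}\int_0^1\!\!\int_0^1\Lambda(1,1;\theta,\theta')\,d\theta\,d\theta'.
\]
\end{corollary}

\begin{corollary}\label{cor:unbounded}
Let $S$ be a convex body and $x$ a starting point. For almost every $v$ with $\sigma_{S,x}(v)>0$ we have
\[
 \limsup_{T\to\infty}\frac{|\Delta_T(S,v,x)|}{\log T}=\infty .
\]
In particular, if $\partial S$ is of class $C^2$ with positive curvature, then the directions for which $S$ is a bounded remainder set form a null set.
\end{corollary}

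We do not know whether subsequences are really needed in Theorem \ref{thm:perimeter}. For convex bodies, the next result determines when $\log T$ is the true order of the remainder, and to what extent the starting point matters.

\begin{theorem}\label{thm:sharp}
Let $S\subset\br^3$ be a convex body.
\begin{enumerate}
\item[(a)] For every $x$ and almost every $v$, the scale $\sigma_{S,x}(v)$ lies between two absolute positive multiples of $\int_{\bs\cap v^\perp}\gamma\,d\ell$. Hence $\Delta_T(S,\cdot,x)=o(\log T)$ in measure if and only if $S$ has zero affine surface area.
\item[(b)] The function $\sigma_{S,x}\in L^2(\bs)$ is the same for all $x$ outside a countable set.
\item[(c)] The exceptional set in \textup{(b)} can be nonempty. For a ball, the scale at the centre is strictly smaller than at a typical starting point.
\end{enumerate}
\end{theorem}

Our proofs follow \cite{kesten1,DF2} in isolating the resonant Fourier modes and in grouping the multiples of each primitive frequency. As there, the Cauchy law arises because resonances at different scales behave like independent rare events. The tools are different, and no dynamics on the space of lattices is used. A single estimate for pairs of great circles replaces both the average over the starting point and the mixing of the diagonal flow. It belongs to the tradition of the second moment arguments of Schmidt \cite{schmidt} and Beck \cite{beck}. To dispense with smoothness, we show that the asymptotic formula of Hlawka \cite{hlawka} and Herz \cite{herz} for the Fourier transform holds in measure for every convex body in $\br^3$.

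Section \ref{sec:proofs} contains the auxiliary results and the proofs of Theorems \ref{thm:convex} and \ref{thm:perimeter}. Theorem \ref{thm:sharp} and the two corollaries are proved in Section \ref{sec:sharp}.

\section{Preliminaries and proofs of Theorems \ref{thm:convex} and \ref{thm:perimeter}}\label{sec:proofs}

\subsection{Primitive vectors and great circles}
We write $e(t)=e^{2\pi it}$. Let $\cP$ contain one vector from each pair $\pm k$ of primitive vectors in $\bz^3$. Every nonzero integer vector is then uniquely of the form $jk$ with $k\in\cP$ and $j\in\bz\setminus\{0\}$. A \emph{shell} is a set $\cP_R=\{k\in\cP:R\leq|k|<2R\}$ with $R\in\{1,2,4,\dots\}$. The sum of $|k|^{-3}$ over a shell is $O(1)$.

For a function $U$ on $\bs$, let $U(u;t)$ be its mean over the circle $\{v\in\bs:u\cdot v=t\}$. Archimedes' formula reads
\begin{equation}\label{eq:arch}
 \int_{\bs}\psi(k\cdot v)U(v)\,dv=\frac{2\pi}{|k|}\int_{-|k|}^{|k|}\psi(s)\,U\Big(\frac{k}{|k|};\frac{s}{|k|}\Big)\,ds .
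\end{equation}
The spherical Radon transform is $\cR U(v)=\int_{\bs\cap v^\perp}U\,d\ell=2\pi U(v;0)$. It is bounded on every $L^p(\bs)$ and annihilates odd functions. With $\kappa_\rho=(2\rho)^{-1}\one_{[-\rho,\rho]}$ we have, for $U\in L^1(\bs)$,
\begin{equation}\label{eq:radon}
 \int_{\bs}U(u)\kappa_\rho(u\cdot v)\,du\longrightarrow\cR U(v)\quad\text{in }L^1(\bs)\text{ as }\rho\to0 .
\end{equation}
Indeed, this is clear for continuous $U$, and the operators on the left are uniformly bounded.

The next lemma will be applied three times.

\begin{lemma}\label{lem:pairs}
Let $0<\rho\leq1$, and let $\cA\subset\cP$ be contained in $N$ shells and consist of vectors of length at least $R_0\geq1$. For $k\in\cA$ let $|\psi_k|\leq|k|^{-2}g_k$, where $g_k$ is even, is nonincreasing on $[0,\infty)$, vanishes outside $[-\rho|k|,\rho|k|]$ and has integral at most $B$. Then
\begin{equation}\label{eq:pairs1}
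 \sum_{k\neq k'}\int_{\bs}|\psi_k(k\cdot v)\psi_{k'}(k'\cdot v)|\,dv\ll N^2B^2 .
\end{equation}
If moreover $\int\psi_k=0$ for every $k$, then
\begin{equation}\label{eq:pairs2}
 \int_{\bs}\Big|\sum_{k\in\cA}\psi_k(k\cdot v)\Big|^2dv\ll\sum_{k\in\cA}\frac{\norm{\psi_k}_2^2}{|k|}+N^2B^2\big(\rho+R_0^{-1/2}\big).
\end{equation}
The implied constants are absolute.
\end{lemma}

\begin{proof}
Fix two shells $\cP_R$ and $\cP_{R'}$ with $R\leq R'$. We first show that for $D\geq1$,
\begin{equation}\label{eq:count}
 \#\{(k,k')\in\cP_R\times\cP_{R'}:0<|k\times k'|\leq D\}\ll RR'D^2+R^2R'D .
\end{equation}
For fixed $k$, the vector $k\times k'$ lies in the plane lattice $\bz^3\cap k^\perp$. This lattice has determinant $|k|$ and no nonzero vector shorter than $1$, so it has $O(D^2/R+D)$ nonzero points of length at most $D$. Each value of $k\times k'$ determines $k'$ modulo $\bz k$, which leaves $O(R'/R)$ choices. There are $O(R^3)$ vectors $k$, and \eqref{eq:count} follows.

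Now let $k\neq k'$ and $D=|k\times k'|$, so that $1\leq D\leq4RR'$. The set of $v\in\bs$ with $|k\cdot v|\leq\eta$ and $|k'\cdot v|\leq\eta'$ has area $O(\eta\eta'/D)$. Indeed, the corresponding points $tv$ with $1\leq t\leq2$ lie in a parallelepiped of volume $O(\eta\eta'/D)$. Writing $g_k$ and $g_{k'}$ as integrals of indicators of symmetric intervals, we get
\begin{equation}\label{eq:abs}
 \int_{\bs}|\psi_k(k\cdot v)\psi_{k'}(k'\cdot v)|\,dv\ll\frac{B^2}{(RR')^2D}.
\end{equation}
By \eqref{eq:count}, the pairs with $D$ in a dyadic range contribute
\begin{equation}\label{eq:dyadic}
 \ll B^2\Big(\frac{D}{RR'}+\frac1{R'}\Big).
\end{equation}
Summation over the dyadic ranges and the pairs of shells gives \eqref{eq:pairs1}.

The map $v\mapsto(s,s')=(k\cdot v,k'\cdot v)$ is two-to-one almost everywhere. Its Jacobian is $|v\cdot(k\times k')|$, and $|v\times(k\times k')|=|sk'-s'k|$. Thus the image of surface measure has density
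\[
 2\big(D^2-|sk'-s'k|^2\big)^{-1/2}\quad\text{on the ellipse }|sk'-s'k|<D .
\]
If $D\geq4\rho|k||k'|$, then $|sk'-s'k|\leq2\rho|k||k'|\leq D/2$ on the support of $\psi_k(s)\psi_{k'}(s')$. There the density equals $2/D+O((\rho RR')^2/D^3)$. When $\int\psi_k=0$, the constant term contributes nothing to $\int\psi_k(k\cdot v)\overline{\psi_{k'}(k'\cdot v)}\,dv$. For this integral, the bound \eqref{eq:abs} can therefore be multiplied by $\min\{1,(\rho RR'/D)^2\}$. With this factor, the sum of \eqref{eq:dyadic} over dyadic $D$ is $O(B^2(\rho+\log(2R')/R'))$. The diagonal terms are given by \eqref{eq:arch}, and we obtain \eqref{eq:pairs2}.
\end{proof}

\subsection{Resonant frequencies}
Let $S$ be a bounded Borel set of finite perimeter. Replacing $S$ by $S-x$, we assume that $x=0$ and write $\Delta_T(v)$ for the remainder. Implied constants may now depend on $S$. Throughout, $T$ is large and
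\[
 n=\log T .
\]
The bounded function $f=\chi_S-\lambda(S)$ has Fourier coefficients $c_0=0$ and $c_l=\widehat{\one_S}(l)=\int_Se(-l\cdot y)\,dy$ for $l\neq0$. Finite perimeter gives $\norm{f(\cdot+y)-f}_2^2\ll|y|$. Averaging Parseval's identity over $|y|\leq1/R$, we find that
\begin{equation}\label{eq:decay}
 \sum_{|l|\geq R}|c_l|^2\ll R^{-1}.
\end{equation}
For a primitive vector $k$ put
\[
 H_k(\tau)=|k|^2\sum_{j\neq0}c_{jk}\frac{e(j\tau)-1}{2\pi ij},\qquad
 \Gamma_k=|k|^2\Big(\sum_{j\neq0}|c_{jk}|^2\Big)^{1/2}.
\]
The function $H_k$ is real and $1$-periodic. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:H}
 |H_k|\leq\Gamma_k,\qquad|H_k(\tau)-H_k(\tau')|\leq\Gamma_k|\tau-\tau'|^{1/2},\qquad\sum_{j\neq0}\frac{|c_{jk}|}{|j|}\ll\frac{\Gamma_k}{|k|^2}.
\end{equation}
The same inequality and \eqref{eq:decay} give, for every shell,
\begin{equation}\label{eq:shell}
 \sum_{k\in\cP_R}\frac{\Gamma_k+\Gamma_k^2}{|k|^3}\ll1,\qquad\sum_{k\in\cP_R}\frac{|c_{jk}|}{|k|}\ll|j|^{-1/2}.
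\end{equation}
The limit law is governed by the following measures on $\bs$, where $\norm{H_k}_1=\int_0^1|H_k|$:
\[
 \fm_T=\frac1n\sum_{k\in\cP,\ |k|\leq\sqrt T}\frac{\norm{H_k}_1}{|k|^3}\big(\delta_{k/|k|}+\delta_{-k/|k|}\big).
\]
Theorems \ref{thm:convex} and \ref{thm:perimeter} rest on two propositions.

\begin{proposition}\label{prop:criterion}
Suppose that $\fm_T$ converges weakly to $A(u)\,du$ along a sequence $T\to\infty$. Then, along the same sequence, $\Delta_T/n$ converges to the Cauchy law with scale $\frac\pi2\cR A$.
\end{proposition}

\begin{proposition}\label{prop:convex}
If $S$ is a convex body, then $\fm_T$ converges weakly to $\frac{\pi}{6\zeta(3)}\Psi_0(u)\,du$ as $T\to\infty$.
\end{proposition}

We start with Proposition \ref{prop:criterion}. Fix $M\geq1$, and put
\[
 R_0=\exp(n^{1/4}),\qquad\eta_k=\frac{M}{n|k|^2},\qquad E_k=\{v\in\bs:|k\cdot v|\leq\eta_k\}.
\]
The set $E_k$ has area $4\pi M/(n|k|^3)$. Let
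\[
 \cK=\{k\in\cP:R_0\leq|k|\leq\sqrt T,\ \Gamma_k\leq n^2\},\qquad
 \Sigma_T(v)=\sum_{k\in\cK}\one_{E_k}(v)\frac{H_k(Tk\cdot v)}{|k|^2\,k\cdot v}.
\]

\begin{lemma}\label{lem:reduction}
For every $\varepsilon>0$,
\[
 \limsup_{T\to\infty}\ \operatorname{area}\{v:|\Delta_T(v)-\Sigma_T(v)|>\varepsilon n\}\ll\frac1{\varepsilon^2M},
\]
with an implied constant independent of $M$ and $\varepsilon$.
\end{lemma}

\begin{proof}
We first replace $\Delta_T$ by a finite sum, then remove some terms by $L^1$ estimates, and finally apply Lemma \ref{lem:pairs}.

\emph{Step 1.} For a function $g$ on $\br$ write $\check g(s)=\int g(t)e(ts)\,dt$. Choose an even Schwartz function $\varphi$ such that $\check\varphi\geq0$ is supported in $[-1,1]$ and equals $1$ on $[-\frac12,\frac12]$. Put $\varphi_0=\varphi/\varphi(0)$ and $W=\one_{[0,T]}*\varphi$. Then $\int\check\varphi_0=1$ and
\[
 \check W(s)=\check\varphi(s)\frac{e(Ts)-1}{2\pi is},\qquad\int\check W=W(0)=\frac12+O(T^{-1}).
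\]
Since $\norm{W-\one_{[0,T]}}_1\ll1$, we have $\Delta_T(v)=\int W(t)f(tv)\,dt+O(1)$.

Choose a smooth radial function $\beta\colon\br^3\to[0,1]$ which equals $1$ for $|\xi|\leq1$ and $0$ for $|\xi|\geq2$. Let $f_R$ have Fourier coefficients $\beta(l/R)c_l$. Then $\norm{f_R}_\infty\ll1$ and $\norm{f-f_R}_2\ll R^{-1/2}$. For $g\in L^1(\bt^3)$ and $m\geq1$, polar coordinates give
\[
 \int_{\bs}\int_m^{m+1}|g(tv)|\,dt\,dv\ll\norm{g}_1 .
\]
Hence replacing $f$ by $f_{T^3}$ causes an error $O(1)$ in $L^1(\bs)$. We also subtract the bounded quantity
\[
 W(0)\int\varphi_0(t)\big(f_{T^3}-f_{\sqrt T}\big)(tv)\,dt .
\]
Up to an error $O(1)$ in $L^1(\bs)$, the remainder $\Delta_T(v)$ is thus equal to
\begin{equation}\label{eq:finite}
 \sum_{k\in\cP}\sum_{j\neq0}c_{jk}\,w_{jk}(jk\cdot v),
\end{equation}
where
\[
 w_l=\beta(l/T^3)\check W-W(0)\big(\beta(l/T^3)-\beta(l/\sqrt T)\big)\check\varphi_0 .
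\]
The function $w_l$ is supported in $[-1,1]$, is zero if $|l|\geq2T^3$, and satisfies
\begin{equation}\label{eq:w}
 |w_l(s)|\ll\min\{T,|s|^{-1}\},\qquad\int w_l=W(0)\beta(l/\sqrt T).
\end{equation}

\emph{Step 2.} By \eqref{eq:arch} and \eqref{eq:w}, a term of \eqref{eq:finite} has $L^1$ norm $O(n|c_{jk}|/(|j||k|))$. Only $O(n)$ shells occur. Put $J=n^4$. By \eqref{eq:shell}, the terms with $|j|>J$ have total norm $O(n^2J^{-1/2})=O(1)$. The same holds for the terms with $|j|>J$ in the expansion of $\Sigma_T$, where $n$ is replaced by $n+\log|j|$ in the bound for one term. By \eqref{eq:H} and \eqref{eq:shell}, the terms with $\Gamma_k>n^2$ have total norm
\[
 \ll n\sum_{|k|<2T^3}n^{-2}\,\Gamma_k^2\,|k|^{-3}\ll1 .
\]
The union of the sets $E_k$ with $|k|<R_0$ has area $O(Mn^{-3/4})$. Outside this union, the terms with $|k|<R_0$ have total norm
\[
 \ll\sum_{|k|<R_0}\Gamma_k|k|^{-3}\log(1/\eta_k)\ll(\log R_0)^2=n^{1/2}.
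\]

Let $\cA=\{k\in\cP:R_0\leq|k|<2T^3,\ \Gamma_k\leq n^2\}$. We have shown that $\Delta_T-\Sigma_T$ equals $\sum_{k\in\cA}\psi_k(k\cdot v)$ up to an error which is $o(n)$ in measure, where
\[
 \psi_k(s)=\sum_{0<|j|\leq J}c_{jk}\Big(w_{jk}(js)-\one_{\cK}(k)\one_{[-\eta_k,\eta_k]}(s)\frac{e(Tjs)-1}{2\pi ijs}\Big).
\]

\emph{Step 3.} Suppose that $k\in\cK$, $|j|\leq J$ and $|s|\leq\eta_k$. Then $\check\varphi(js)=\beta(jk/T^3)=1$, since $J\eta_k\leq1/2$. So the bracket in the definition of $\psi_k$ is $O(1)$. Together with \eqref{eq:w} and \eqref{eq:H}, this gives
\[
 |\psi_k(s)|\ll\frac{\Gamma_k}{|k|^2\max\{\eta_k,|s|\}},\qquad
 \frac{\norm{\psi_k}_2^2}{|k|}\ll\frac nM\cdot\frac{\Gamma_k^2}{|k|^3}\qquad(k\in\cK).
\]
For $k\in\cA\setminus\cK$ we have $|k|>\sqrt T$, and \eqref{eq:w} gives
\[
 \norm{\psi_k}_2\ll\sum_{0<|j|\leq J}|c_{jk}|\,(T/|j|)^{1/2}\ll\Gamma_k|k|^{-2}(T\log J)^{1/2}.
\]
It follows from \eqref{eq:shell} that
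\begin{equation}\label{eq:diag}
 \sum_{k\in\cA}\frac{\norm{\psi_k}_2^2}{|k|}\ll\frac{n^2}{M}+\log n .
\end{equation}
Moreover, for every $k\in\cA$,
\begin{equation}\label{eq:env}
 |\psi_k(s)|\ll n^2|k|^{-2}\min\{T^2,|s|^{-1}\}\one_{[-1,1]}(s).
\end{equation}

It remains to deal with the means $m_k=\int\psi_k$. With $\operatorname{Si}(t)=\int_0^t s^{-1}\sin s\,ds$, we have
\[
 m_k=\sum_{0<|j|\leq J}\frac{c_{jk}}{|j|}\Big(W(0)\beta(jk/\sqrt T)-\frac{\one_{\cK}(k)}{\pi}\operatorname{Si}(2\pi|j|T\eta_k)\Big).
\]
The bracket is always bounded, and it vanishes for $|k|\geq2\sqrt T$. For $|k|\leq\sqrt T/J$ it is $O(n^{-7})$, because then $\beta(jk/\sqrt T)=1$, $T\eta_k\geq n^7$, and $\operatorname{Si}(t)=\pi/2+O(1/t)$. Only $O(\log n)$ shells lie between these two ranges. Hence $\sum_k|m_k|/|k|\ll\log n$.

We may therefore replace $\psi_k$ by $\psi_k-m_k\check\varphi_0$, at the cost of an error $O(\log n)$ in $L^1(\bs)$. The new functions have integral zero, and they still satisfy \eqref{eq:diag} and \eqref{eq:env}, as $|m_k|\ll\Gamma_k|k|^{-2}$. Apply \eqref{eq:pairs2} with $N\ll n$, $B\ll n^3$ and $\rho=1/R_0$. The squared $L^2$ norm of the new sum is
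\[
 \ll n^2/M+\log n+n^8R_0^{-1/2}.
\]
Chebyshev's inequality finishes the proof.
\end{proof}

We turn to the characteristic function of $\Sigma_T/n$. Fix $\omega\in\br$. Unless stated otherwise, implied constants in the rest of this subsection may depend on $M$ and $\omega$. For $k\in\cK$ put
\[
 F_k(X,\tau)=\begin{cases}\exp(i\omega H_k(\tau)/X),&0<|X|\leq M,\\1,&\text{otherwise,}\end{cases}
 \qquad\bar F_k(X)=\int_0^1F_k(X,\tau)\,d\tau .
\]
Here the bar denotes an average. By \eqref{eq:H} and the bound $\Gamma_k\leq n^2$,
\begin{equation}\label{eq:Freg}
 |F_k(X,\tau)-F_k(X',\tau')|\ll n^4\big(|X-X'|+|\tau-\tau'|^{1/2}\big)\quad\text{if }\tfrac1n\leq|X|,|X'|\leq M .
\end{equation}
Define functions on the sphere by
\[
 X_k(v)=n|k|^2k\cdot v,\qquad Z_k(v)=F_k(X_k(v),Tk\cdot v),\qquad\bar Z_k(v)=\bar F_k(X_k(v)).
\]
For $I\subset(0,\frac12]$ let $\cK_I=\{k\in\cK:n^{-1}\log|k|\in I\}$ and
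\[
 Z_I=\prod_{k\in\cK_I}Z_k,\qquad\bar Z_I=\prod_{k\in\cK_I}\bar Z_k,\qquad\cN_I=\sum_{k\in\cK_I}\one_{E_k}.
\]
Thus $e^{i\omega\Sigma_T/n}=Z_{(0,1/2]}$ almost everywhere. If $I$ is a union of at most two intervals, with total length $|I|$, then $\cK_I$ meets $O(n|I|+1)$ shells. The formula for the area of $E_k$, and \eqref{eq:pairs1} with $\psi_k=\one_{[-\eta_k,\eta_k]}$ and $B=2M/n$, give
\begin{equation}\label{eq:moments}
 \int\cN_I\ll|I|+o(1),\qquad\int\cN_I(\cN_I-1)\ll|I|^2+o(1).
\end{equation}
Since $|Z_k|\leq1$ and $Z_k=1$ outside $E_k$, we have
\begin{equation}\label{eq:linear}
 Z_I=1+\sum_{k\in\cK_I}(Z_k-1)+O\big(\cN_I(\cN_I-1)\big),
\end{equation}
and the same holds for $\bar Z_I$.

The following notion keeps track of the scale on which a function varies.

\begin{definition}
A uniformly bounded family $U=(U_T)$ of measurable functions on $\bs$ has \emph{level at most} $q\geq0$ if, for every $q'>q$, there are uniformly bounded functions $\tilde U_T$ with Lipschitz constant $O(T^{q'})$ such that $\norm{U_T-\tilde U_T}_1\to0$.
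\end{definition}

Finite sums and products preserve this property. A fixed bounded function has level $0$.

\begin{lemma}\label{lem:level}
Let $I=(a,b]\subset(0,\frac12]$. Then $\bar Z_I$ has level at most $3b$, and $Z_I$ has level at most $1+b$.
\end{lemma}

\begin{proof}
Let $q'>1+b$, and note that $1+b\geq3b$. Let $\tilde U_T(v)$ be the average of $Z_I$ over the cap of radius $T^{-q'}$ about $v$. This function has Lipschitz constant $O(T^{q'})$. Its distance from $Z_I(v)$ is at most the sum of the oscillations of the $Z_k$ on the cap.

On the cap, $X_k$ and $Tk\cdot v$ vary by $O(T^{-\varepsilon})$, for some fixed $\varepsilon>0$. The oscillation of $Z_k$ is therefore zero if $|X_k(v)|>M+1/n$. By \eqref{eq:Freg}, it is $O(n^4T^{-\varepsilon/2})$ if $2/n\leq|X_k(v)|\leq M-1/n$. The remaining $v$ form a set of area $O(n^{-2}|k|^{-3})$. The oscillation thus has integral $O(n^{-2}|k|^{-3})$, and summing over $k$ gives $\norm{Z_I-\tilde U_T}_1\ll1/n$. For $\bar Z_I$ only the variation of $X_k$ matters, so $q'>3b$ suffices.
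\end{proof}

Consider the real numbers
\begin{equation}\label{eq:zk}
 z_k=\int_{\br}\big(\bar F_k(X)-1\big)\,dX=\int_0^1\!\int_{-M}^M\Big(\cos\frac{\omega H_k(\tau)}{X}-1\Big)\,dX\,d\tau\in[-4M,0]
\end{equation}
and the measures
\begin{equation}\label{eq:zmeasure}
 \frac1n\sum_{k\in\cK}\frac{z_k}{|k|^3}\,\delta_{(n^{-1}\log|k|,\;k/|k|)}
\end{equation}
on $[0,\frac12]\times\bs$. The analogous measures with weights $1$, summed over all nonzero integer vectors of length at most $\sqrt T$, converge to $dt\,du$. Hence every sequence of times has a subsequence along which \eqref{eq:zmeasure} converges weakly to $z(t,u)\,dt\,du$, with $-4M\leq z\leq0$. We work along such a subsequence, and put
\[
 \Phi_I=\cR\Big(\int_Iz(t,\cdot)\,dt\Big).
\]
Then $\Phi_I\leq0$ and $|\Phi_I|\ll|I|$.

\begin{lemma}\label{lem:linear}
Let $I=(a,b]\subset(0,\frac12]$.
\begin{enumerate}
\item[(i)] If $U$ has level at most $3a$, then $\int U\big(\sum_{k\in\cK_I}(\bar Z_k-1)-\Phi_I\big)\to0$.
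\item[(ii)] If $U$ has level at most $1+a$, then $\int U\sum_{k\in\cK_I}(Z_k-\bar Z_k)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both sums are $O(\cN_I)$. By \eqref{eq:moments}, shortening $I$ by $\delta$ at both ends changes the integrals by $O(\delta)+o(1)$. The sums are also bounded in $L^2$, so $U$ may be replaced by a Lipschitz approximation. We may thus assume that $0<a<b<\frac12$ and that $U$ has Lipschitz constant $O(T^q)$, where $0\leq q<3a$ in (i) and $0\leq q<1+a$ in (ii). The circle means $U(u;t)$ then have Lipschitz constant $O(T^q)$ in $t\in[-\frac12,\frac12]$.

(i) We have $\bar Z_k(v)-1=\psi_k(k\cdot v)$, where $\psi_k$ is supported in $[-\eta_k,\eta_k]$ and
\[
 \int\psi_k=\frac{z_k}{n|k|^2},\qquad\norm{\psi_k}_1\ll\frac1{n|k|^2}.
\]
Choose $\varepsilon>0$ with $q+2\varepsilon<3a$, and put $r_k=T^\varepsilon|k|^{-2}\geq\eta_k$. We spread out $\psi_k$ in two stages.

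First we replace $\psi_k$ by $z_kn^{-1}|k|^{-2}\kappa_{r_k}$, which has the same integral. By \eqref{eq:arch}, this changes the integral against $U$ by
\[
 \ll\frac1{n|k|^3}\cdot\frac{T^qr_k}{|k|}\leq\frac{T^{-\varepsilon}}{n|k|^3}.
\]
The sum of these errors tends to zero.

Next we fix $\rho\in(0,1)$ and replace $\kappa_{r_k}$ by $\kappa_{\rho|k|}$. For large $T$ we have $r_k\leq\rho|k|$. The differences
\[
 z_kn^{-1}|k|^{-2}(\kappa_{r_k}-\kappa_{\rho|k|})
\]
have integral zero and satisfy the assumptions of Lemma \ref{lem:pairs} with $N\ll n$ and $B\ll1/n$. The diagonal sum in \eqref{eq:pairs2} is $\ll\sum_kn^{-2}|k|^{-5}r_k^{-1}\ll T^{-\varepsilon}$. So this replacement changes the integral by $O(\rho^{1/2})+o(1)$.

The resulting function is
\[
 \frac1n\sum_{k\in\cK_I}\frac{z_k}{|k|^3}\,\kappa_\rho\Big(\frac{k}{|k|}\cdot v\Big).
\]
The limit of \eqref{eq:zmeasure} is absolutely continuous. Hence this function converges boundedly, for every $v$, to $\int_I\int_{\bs}z(t,u)\kappa_\rho(u\cdot v)\,du\,dt$. Letting $\rho\to0$ and using \eqref{eq:radon}, we obtain (i).

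(ii) We apply \eqref{eq:arch} to
\[
 \psi_k(s)=F_k(n|k|^2s,Ts)-\bar F_k(n|k|^2s),
\]
and divide the $s$-axis into intervals of length $1/T$. On such an interval $X=n|k|^2s$ varies by at most $nT^{2b-1}$. Near the support of $\psi_k$, the circle mean of $U$ varies by $O(T^{q-1-a})$. Both bounds are $O(T^{-\varepsilon})$ for some $\varepsilon>0$.

The intervals which meet $\{|X|\leq1/n\}$ or $\{|X|=M\}$ have total length $O(n^{-2}|k|^{-2})$. On each other interval in the support of $\psi_k$ we freeze $X$ and the circle mean. By \eqref{eq:Freg}, this changes the integrand by $O(n^4T^{-\varepsilon})$. The frozen integrand has integral zero, because $Ts$ runs through a full period. Altogether,
\[
 \int U(Z_k-\bar Z_k)\ll n^{-2}|k|^{-3},
\]
and the sum over $k$ is $O(1/n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
We keep $M$, $\omega$ and the subsequence chosen above. The proof has three steps.

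\emph{Step 1.} Let $I=(a,b]$, and let $U$ have level at most $3a$. We claim that
\begin{equation}\label{eq:step1}
 \int U\big(\bar Z_I-e^{\Phi_I}\big)\longrightarrow0 .
\end{equation}
Divide $I$ into $L$ equal intervals $I_i=(a_{i-1},a_i]$. Then
\[
 \bar Z_I-e^{\Phi_I}=\sum_{i=1}^L\bar Z_{(a,a_{i-1}]}\,\big(\bar Z_{I_i}-e^{\Phi_{I_i}}\big)\,e^{\Phi_{(a_i,b]}} .
\]
By \eqref{eq:moments} and \eqref{eq:linear}, the middle factor equals $\sum_{k\in\cK_{I_i}}(\bar Z_k-1)-\Phi_{I_i}$, up to an error $O(L^{-2})+o(1)$ in $L^1$. By Lemma \ref{lem:level}, the product of $U$ and the two outer factors has level at most $3a_{i-1}$. Lemma \ref{lem:linear}(i) shows that the integral in \eqref{eq:step1} is $O(1/L)+o(1)$. As $L$ is arbitrary, the claim follows.

\emph{Step 2.} Let $U$ be a fixed bounded function. We claim that
\begin{equation}\label{eq:step2}
 \int U\big(Z_{(0,1/2]}-\bar Z_{(0,1/2]}\big)\longrightarrow0 .
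\end{equation}
Divide $(0,\frac12]$ into $L$ equal intervals and telescope. It suffices to show, for each of these intervals $I=(a,b]$, that
\begin{equation}\label{eq:term}
 \int U\,Z_{(0,a]}\,(Z_I-\bar Z_I)\,\bar Z_{(b,1/2]}=O(L^{-2})+o(1).
\end{equation}
Put $c=\max\{b,(1+a)/3\}$ and $d=(1+b)/3$. Then $b\leq c\leq d\leq\frac12$ and $d-c\leq1/L$. Write
\[
 \bar Z_{(b,1/2]}=\bar Z_{(b,c]}\,\bar Z_{(c,d]}\,\bar Z_{(d,1/2]} .
\]
All factors in \eqref{eq:term} other than $\bar Z_{(d,1/2]}$ have level at most $1+b=3d$. By \eqref{eq:step1}, we may replace $\bar Z_{(d,1/2]}$ by $e^{\Phi_{(d,1/2]}}$.

Next, $(Z_I-\bar Z_I)(\bar Z_{(c,d]}-1)$ vanishes unless $\cN_{I\cup(c,d]}\geq2$. By \eqref{eq:moments}, replacing $\bar Z_{(c,d]}$ by $1$ costs $O(L^{-2})+o(1)$. By \eqref{eq:linear}, we may replace $Z_I-\bar Z_I$ by $\sum_{k\in\cK_I}(Z_k-\bar Z_k)$ at the same cost.

This sum is now multiplied by $U\,Z_{(0,a]}\,\bar Z_{(b,c]}\,e^{\Phi_{(d,1/2]}}$. That product has level at most $1+a$, since either $(b,c]$ is empty or $3c=1+a$. Lemma \ref{lem:linear}(ii) gives \eqref{eq:term}, and hence \eqref{eq:step2}.

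\emph{Step 3.} By \eqref{eq:step1} and \eqref{eq:step2},
\begin{equation}\label{eq:limitM}
 \int Ue^{i\omega\Sigma_T/n}\longrightarrow\int Ue^{\cR g},\qquad g(u)=\int_0^{1/2}z(t,u)\,dt .
\end{equation}
From now on the implied constants are independent of $M$. Since $\int_\br(1-\cos(s/X))\,dX=\pi|s|$, formula \eqref{eq:zk} gives
\[
 \big|z_k+\pi|\omega|\,\norm{H_k}_1\big|\leq\omega^2\Gamma_k^2/M .
\]
By \eqref{eq:shell}, the vectors $k\notin\cK$ contribute $O(n^{-3/4})$ to the mass of $\fm_T$. Passing to weak limits and using \eqref{eq:shell} again, we get
\[
 \int_{\bs}\big|g(u)+g(-u)+\pi|\omega|A(u)\big|\,du\ll\omega^2/M .
\]
With $\sigma=\frac\pi2\cR A$, it follows that $\norm{\cR g+|\omega|\sigma}_1\ll\omega^2/M$. Both $\cR g$ and $-|\omega|\sigma$ are nonpositive. So for $|U|\leq1$, the limit in \eqref{eq:limitM} is within $O(\omega^2/M)$ of $\int Ue^{-|\omega|\sigma}$.

Every subsequence of the given sequence has a further subsequence to which this argument applies. Using Lemma \ref{lem:reduction}, we conclude that along the whole given sequence
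\[
 \limsup\Big|\int U\big(e^{i\omega\Delta_T/n}-e^{-|\omega|\sigma}\big)\Big|\ll|\omega|\varepsilon+\frac1{\varepsilon^2M}+\frac{\omega^2}{M}.
\]
Now let $M\to\infty$, and then $\varepsilon\to0$.
\end{proof}

\subsection{The Fourier transform of a convex body}
In this subsection $S$ is a convex body, and $\fs$ is its surface area measure on $\bs$. Besides \eqref{eq:taylor}, we use two classical facts; see \cite{schneider} and \cite{hug}. The absolutely continuous part of $\fs$ has density $\gamma^2$, so in particular $\gamma\in L^2(\bs)$. The projection of $S$ along a unit vector $y$ has area $\frac12\int|y\cdot u|\,d\fs(u)$.

\begin{lemma}\label{lem:section}
Suppose that \eqref{eq:taylor} holds at $u$, and let $V(t)$ be the area of the section $\{y\in S:y\cdot u=h(u)-t\}$. Then $V(t)/t\to2\pi\gamma(u)$ as $t\to0^+$.
\end{lemma}

\begin{proof}
Let $S_t=\{(y,s)\in u^\perp\times\br:p(u)+\sqrt t\,y-tsu\in S\}$. This convex body contains $(0,0)$ and lies in $\{s\geq0\}$. For $w\in u^\perp$ put $q(w)=w\cdot Q(u)w$. By \eqref{eq:taylor},
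\[
 h_t(w):=\max_{(y,s)\in S_t}(w\cdot y-s)=\frac{h(u+\sqrt t\,w)-h(u)-\sqrt t\,p(u)\cdot w}{t}\longrightarrow\frac{q(w)}2
\]
locally uniformly. Let $C_t$ be the projection of $S_t\cap\{s\leq1\}$ to $u^\perp$. By Lagrange duality, its support function is
\[
 \max_{y\in C_t}w\cdot y=\inf_{r>0}\frac{1+h_t(rw)}{r}.
\]
This converges to $\sqrt{2q(w)}$. The upper bound follows by fixing $r$. For the lower bound, let $0<c<\sqrt{2q(w)}$. The convex functions $1+h_t(rw)-cr$ of $r\geq0$ converge locally uniformly to a positive function tending to infinity. They are therefore positive everywhere when $t$ is small. If $q(w)=0$, the lower bound holds because $0\in C_t$.

Thus $C_t$ converges to the possibly degenerate ellipse with support function $\sqrt{2q}$, whose area is $2\pi\gamma(u)$. Any point of $S$ at depth at most $t$ can be moved to depth exactly $t$ by going a distance $O(t)$ towards a fixed interior point of $S$. Hence the section $\{y:(y,1)\in S_t\}$ is within Hausdorff distance $O(\sqrt t)$ of $C_t$. Its area is $V(t)/t$, and the lemma follows.
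\end{proof}

In what follows, $\xi$ ranges over a fixed annulus $\Omega=\{C^{-1}\leq|\xi|\leq C\}$ with $C>1$ arbitrary. We write $u=\xi/|\xi|$, and $R$ tends to infinity.

\begin{lemma}\label{lem:fourier}
Let
\[
 P_R(\xi)=|R\xi|^2\,\widehat{\one_S}(R\xi),\qquad
 P_R^*(\xi)=-\frac{\gamma(u)e(-h(R\xi))+\gamma(-u)e(h(-R\xi))}{2\pi}.
\]
Then $P_R$ is bounded in $L^2(\Omega)$, and $P_R-P_R^*\to0$ in measure on $\Omega$.
\end{lemma}

\begin{proof}
Put $m(\xi)=(\gamma(u)^2+\gamma(-u)^2)/(4\pi^2)$. We compute the limits of $|P_R|^2$, $|P_R^*|^2$ and $P_R\overline{P_R^*}$ against a test function $\phi\in C_c^\infty(\br^3\setminus\{0\})$.

The function $|\widehat{\one_S}|^2$ is the Fourier transform of the covariogram $G(y)=\lambda(S\cap(S+y))$. With $\phi_1=|\xi|^4\phi$ we have $\int\widehat\phi_1=0$, and so
\[
 \int\phi|P_R|^2=\int R\big(G(y/R)-G(0)\big)\widehat\phi_1(y)\,dy .
\]
By considering chords parallel to $y$, one sees that $R(G(0)-G(y/R))$ increases to $|y|$ times the area of the projection of $S$ along $y$. This is Matheron's formula \cite{matheron}. The limit equals $\frac12\int|y\cdot u|\,d\fs(u)$. Away from the origin, the Fourier transform of $|s|$ is $-1/(2\pi^2r^2)$, whence
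\[
 \int|y\cdot u|\,\widehat\phi_1(y)\,dy=-\frac1{2\pi^2}\int_\br\phi_1(ru)\frac{dr}{r^2}.
\]
It follows that
\begin{equation}\label{eq:square}
 \int\phi|P_R|^2\longrightarrow\frac1{4\pi^2}\int_{\bs}\int_\br\phi(ru)r^2\,dr\,d\fs(u)=\int\phi\,m\,d\xi+\int\phi\,d\fs',
\end{equation}
where $\fs'$ is a locally finite measure singular with respect to Lebesgue measure. In particular, $P_R$ is bounded in $L^2(\Omega)$.

Since $h(u)+h(-u)>0$, the Riemann--Lebesgue lemma in the radial variable gives $\int\phi|P_R^*|^2\to\int\phi\,m$.

For the mixed term, fix $u$ such that \eqref{eq:taylor} holds at $\pm u$. Let $g\in C_c^\infty(0,\infty)$ and $\check g(t)=\int g(r)e(rt)\,dr$. With $V$ as in Lemma \ref{lem:section},
\[
 \int g(r)P_R(ru)e(Rrh(u))\,dr=-\frac1{4\pi^2}\int_0^\infty RV(t/R)\,\check g''(t)\,dt .
\]
The quotient $V(t)/t$ is bounded, and $\int_0^\infty t\check g''(t)\,dt=\check g(0)$. So the right side tends to $-\frac{\gamma(u)}{2\pi}\int g$. We apply the same formula at $-u$ and take complex conjugates. Together, the two limits give
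\[
 \int_0^\infty\phi(ru)P_R(ru)\overline{P_R^*(ru)}\,r^2\,dr\longrightarrow m(u)\int_0^\infty\phi(ru)\,r^2\,dr .
\]
As a function of $u$, the left side is bounded by $\gamma(u)+\gamma(-u)$ times a function which stays bounded in $L^2(\bs)$. It is therefore uniformly integrable, and $\int\phi P_R\overline{P_R^*}\to\int\phi\,m$.

Combining the three limits, we obtain $\int\phi|P_R-P_R^*|^2\to\int\phi\,d\fs'$. Let $\varepsilon>0$. Since $\fs'$ is singular, we can choose $\phi\geq0$ with $\int\phi\,d\fs'<\varepsilon$ such that $\phi\geq1$ on all of $\Omega$ except a set of measure less than $\varepsilon$. This proves convergence in measure.
\end{proof}

To pass to lattice points, let $k=k_R(\xi)$ be the vector of integer parts of the coordinates of $R\xi$. Let $\one_{\mathrm{pr}}$ be the indicator of the primitive vectors. With $\mu$ the M\"obius function, put
\[
 \varrho(y)=\zeta(3)\sum_{d\geq1,\ dy\in\bz^3}\frac{\mu(d)}{d^3},\qquad y\in\br^3 .
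\]
This function is even, equals $1$ on $\bz^3$, and vanishes outside $\bq^3$.

\begin{lemma}\label{lem:phases}
Let $F\colon\br^3\to\br$ be Lipschitz and positively homogeneous of degree one. Then $\one_{\mathrm{pr}}(k)e(F(k))$ converges to $\varrho(\nabla F(\xi))/\zeta(3)$ in the weak-$*$ topology of $L^\infty(\Omega)$. In particular, the measure $\nu_{y,y'}$ exists, and
\begin{equation}\label{eq:nu}
 \int e(m\theta+m'\theta')\,d\nu_{y,y'}=\varrho(my+m'y'),\qquad(m,m')\in\bz^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\one_{\mathrm{pr}}(k)=\sum_d\mu(d)\one_{d\bz^3}(k)$. The $d$th term has norm $O(d^{-3})$ in $L^1(\Omega)$, uniformly for large $R$. It therefore suffices to show, for fixed $d$, that $G_R(\xi)=\one_{d\bz^3}(k)e(F(k))$ converges weak-$*$ to $d^{-3}\one_{\bz^3}(d\nabla F(\xi))$.

The function $F$ is differentiable at almost every $\xi$. At such a point, homogeneity gives
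\begin{equation}\label{eq:euler}
 F(R\xi+y)=\nabla F(\xi)\cdot(R\xi+y)+o(1)
\end{equation}
uniformly for bounded $y$. On the set where $d\nabla F\in\bz^3$, it follows that $G_R-\one_{d\bz^3}(k)\to0$ pointwise. Moreover, $\one_{d\bz^3}(k)$ converges weak-$*$ to $d^{-3}$.

For a standard basis vector $\mathbf e_i$, formula \eqref{eq:euler} also gives
\[
 G_R(\xi+d\mathbf e_i/R)-e(d\,\partial_iF(\xi))G_R(\xi)\longrightarrow0
\]
almost everywhere. Translation is continuous in $L^1$. Hence every weak-$*$ limit point $G$ of $G_R$ satisfies $G=e(d\,\partial_iF)G$ for $i=1,2,3$, and so vanishes where $d\nabla F\notin\bz^3$. This proves the first assertion. The second is the case of linear $F$, combined with Weyl's criterion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:convex}]
We first show that for every $j\neq0$,
\begin{equation}\label{eq:lattice}
 j^2|k|^2c_{jk}+\frac{\gamma(u)e(-jh(k))+\gamma(-u)e(jh(-k))}{2\pi}\longrightarrow0
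\end{equation}
in measure on $\Omega$. By conjugation we may assume that $j\geq1$. For $y\in[0,1]^3$ put
\begin{align*}
 Y_R(\xi,y)={}&j^2|R\xi|^2\,\widehat{\one_S}\big(j(R\xi-y)\big)\\
 &+\frac{\gamma(u)e(-jh(R\xi-y))+\gamma(-u)e(jh(y-R\xi))}{2\pi}.
\end{align*}
For fixed $y$, this tends to zero in measure. To see this, apply Lemma \ref{lem:fourier} with parameter $jR$ at the point $\xi-y/R$, and use the continuity of translation in $L^2$ for the functions $\gamma(\pm\xi/|\xi|)$.

The Lipschitz constant of $Y_R(\xi,\cdot)$, as a function of $\xi$, is bounded in $L^2(\Omega)$. For the second term this is clear. For the first, the Sobolev inequality on the unit cube reduces the claim to the bound
\[
 \int_{|\xi|\geq R}|\partial^\iota\widehat{\one_S}(\xi)|^2\,d\xi\ll R^{-1},\qquad|\iota|\leq3 .
\]
This bound is proved like \eqref{eq:decay}, since $\partial^\iota\widehat{\one_S}$ is the Fourier transform of a polynomial times $\one_S$. Using a finite net in the cube, we conclude that $\sup_y|Y_R(\xi,y)|\to0$ in measure. The choice $y=R\xi-k$ gives \eqref{eq:lattice}.

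By \eqref{eq:shell}, the function $\one_{\mathrm{pr}}(k)\Gamma_k$ is bounded in $L^2(\Omega)$. The terms with $|j|>J$ contribute $O(\Gamma_kJ^{-1/2})$ to $H_k$. We may therefore insert \eqref{eq:lattice} in the definition of $H_k$. In view of the identity
\[
 \sum_{j\neq0}\frac{e(jt)}{2\pi ij^3}=\frac{2\pi^2}{3}B_3(t),
\]
this yields
\begin{equation}\label{eq:model}
 \one_{\mathrm{pr}}(k)\Big(\norm{H_k}_1-\frac\pi3\Lambda\big(\gamma(u),\gamma(-u);-h(k),h(-k)\big)\Big)\longrightarrow0
\end{equation}
in measure. The left side is bounded in $L^2(\Omega)$, so it also tends to zero in $L^1(\Omega)$.

Now apply Lemma \ref{lem:phases} to $F(\xi)=-mh(\xi)+m'h(-\xi)$, whose gradient is $-mp(u)-m'p(-u)$. By \eqref{eq:nu}, for every trigonometric polynomial $g$ on $\bt^2$,
\[
 \one_{\mathrm{pr}}(k)\,g\big(-h(k),h(-k)\big)\longrightarrow\frac1{\zeta(3)}\int g\,d\nu_{p(u),p(-u)}\quad\text{weak-}*.
\]
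The Fej\'er means of $\Lambda(a,a';\cdot,\cdot)$ have coefficients $O(a+a')$. They approximate it uniformly with error $o(a+a')$, uniformly in $a,a'\geq0$. Since $\gamma\in L^2$, it follows from \eqref{eq:model} that
\[
 \one_{\mathrm{pr}}(k)\norm{H_k}_1\longrightarrow\frac{\pi}{3\zeta(3)}\Psi_0(u)\quad\text{weakly in }L^2(\Omega).
\]
Hence, for every continuous function $U$ on $\bs$,
\[
 \sum_{\substack{k\text{ primitive}\\R\leq|k|<2R}}\frac{\norm{H_k}_1}{|k|^3}\,U\Big(\frac k{|k|}\Big)\longrightarrow\frac{\pi\log2}{3\zeta(3)}\int_{\bs}\Psi_0U .
\]
We have $\norm{H_{-k}}_1=\norm{H_k}_1$, and the measure $\fm_T$ involves $n/(2\log2)+O(1)$ shells. Averaging over these shells proves the proposition.
\end{proof}

\subsection{Proof of Theorems \ref{thm:convex} and \ref{thm:perimeter}}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
A convex body has finite perimeter. Passing from $S$ to $S-x$ leaves $\gamma$ unchanged and replaces $p(u)$ by $p(u)-x$. By Propositions \ref{prop:criterion} and \ref{prop:convex}, the functions $\Delta_T(S,\cdot,x)/\log T$ converge to the Cauchy law with scale
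\[
 \frac\pi2\cdot\frac{\pi}{6\zeta(3)}\,\cR\Psi_x ,
\]
which is \eqref{eq:scale}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perimeter}]
For continuous $U$, the Cauchy--Schwarz inequality and \eqref{eq:shell} give
\[
 \Big|\int U\,d\fm_T\Big|^2\ll\frac1n\sum_{k\in\bz^3,\ 0<|k|\leq\sqrt T}\frac{|U(k/|k|)|^2}{|k|^3}\longrightarrow\frac12\norm{U}_2^2 .
\]
So the measures $\fm_T$ have bounded mass, and each of their weak limit points is of the form $A(u)\,du$ with $A\in L^2(\bs)$. Proposition \ref{prop:criterion} gives the first assertion. Every limit law is a probability law, so the family is tight as $T\to\infty$. This is the second assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

All three parts are read off from the formula \eqref{eq:scale}. The corollaries are deduced at the end of the section.

\begin{proof}[Proof of Theorem \ref{thm:sharp}\textup{(a)}]
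We show that $\Lambda(a,a';\theta,\theta')$ is comparable to $a+a'$ for $a,a'\geq0$. By homogeneity and compactness, it suffices to prove that $\Lambda>0$ when $a+a'=1$. If $\Lambda=0$, then $aB_3(\theta+\tau)+a'B_3(\theta'+\tau)$ is constant in $\tau$. Its first two Fourier coefficients give
\[
 a\,e(\theta)+a'e(\theta')=0,\qquad a\,e(2\theta)+a'e(2\theta')=0 .
\]
The first equation forces $a=a'=\frac12$ and $e(\theta)=-e(\theta')$. Then $e(2\theta)=e(2\theta')$, which contradicts the second.

Thus $\Psi_x(u)$ is comparable to $\gamma(u)+\gamma(-u)$, and $\sigma_{S,x}$ is comparable to $\cR\gamma$. The latter vanishes almost everywhere exactly when $\gamma$ does, that is, when the affine surface area is zero. By Theorem \ref{thm:convex}, this is equivalent to $\Delta_T/\log T\to0$ in measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}\textup{(b)}]
Let $E=\{u:\gamma(u)+\gamma(-u)>0\}$. Outside $E$ we have $\Psi_x=0$ for all $x$. For $(m,m')\in\bz^2\setminus\{0\}$ and $q\in\bq^3$, consider the set
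\[
 \{u\in E:mp(u)+m'p(-u)=q+(m+m')x\}.
\]
If all these sets are null, then by \eqref{eq:nu} the measure in the definition of $\Psi_x(u)$ is Lebesgue measure for almost every $u\in E$. It is therefore enough to show that they are all null for $x$ outside a countable set.

If $m+m'\neq0$, the sets belonging to different $x$ are disjoint, so only countably many of them have positive area. If $m+m'=0$, then the function $h(\xi)+h(-\xi)-q\cdot\xi/m$ vanishes on the cone over the set. At a density point of this cone where the function has a second order expansion, that expansion must be zero. Hence $Q(u)+Q(-u)=0$ for almost every $u$ in the set. Both maps are positive semidefinite, so both vanish, which is impossible for $u\in E$. The set is thus null for every $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}\textup{(c)} and Corollary \ref{cor:ball}]
For a ball with centre $c$ and radius $r$ we have $\gamma=r$ and $p(u)=c+ru$. By \eqref{eq:nu}, the measure in the definition of $\Psi_x(u)$ has Fourier coefficients
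\[
 \varrho\big((m+m')(c-x)+(m-m')ru\big).
\]
For almost every $u$, this is $0$ if $m\neq m'$ and $\varrho(2m(c-x))$ if $m=m'$. So the measure depends only on $x-c$, and it is Lebesgue measure if $x-c\notin\bq^3$. It follows that $\sigma_{S,x}$ is a constant multiple of $r$, and it is positive by part (a). As a great circle has length $2\pi$, Corollary \ref{cor:ball} follows from \eqref{eq:scale}.

Let $s$ and $t$ be independent and uniform on $\bt$. Lebesgue measure on $\bt^2$ is the law of $(s+t,s-t)$, while for $x=c$ the measure above is the law of $(t,-t)$. The function $g_t(\tau)=B_3(\tau+t)+B_3(\tau-t)$ is odd, and therefore
\[
 \Lambda(1,1;s+t,s-t)=\int_0^1|g_t(\tau)-g_t(s)|\,d\tau=\int_0^1\max\{|g_t(\tau)|,|g_t(s)|\}\,d\tau .
\]
This is at least $\int_0^1|g_t|=\Lambda(1,1;t,-t)$. Since $g_t$ is continuous and $g_t(0)=0$, the inequality is strict whenever $g_t(s)\neq0$. That happens for a set of $(s,t)$ of positive measure, which proves (c).
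\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unbounded}]
Suppose that the first assertion fails. Then there are constants $K$ and $T_0$ and a set $E\subset\{\sigma_{S,x}>0\}$ of positive area such that $|\Delta_T(S,v,x)|\leq K\log T$ for all $v\in E$ and $T\geq T_0$. Let $v$ be uniformly distributed on $E$. The limit law of $\Delta_T/\log T$ is then supported in $[-K,K]$. By Theorem \ref{thm:convex}, it is also the law of $\sigma_{S,x}(v)\mathfrak C$, which has unbounded support. This is a contradiction.

If $\partial S$ is of class $C^2$ with positive curvature, then $\gamma>0$ everywhere. By Theorem \ref{thm:sharp}(a) we have $\sigma_{S,x}>0$ almost everywhere, and the second assertion follows.
\end{proof}

\end{document}
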